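\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\JJ}{\mathcal J}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathsf p}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Crit}{\operatorname{Crit}}

\begin{document}

\title{Finite groups and Hofer's metric under the quantum limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Newman's theorem for Hofer's metric: on every closed symplectic manifold, some Hofer ball about the identity contains no nontrivial finite group. Its radius is a universal multiple of the least area of a holomorphic sphere. The proof shows that a nondegenerate map whose iterates stay in this ball has many periodic points.
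\end{abstract}

\maketitle

\section{Introduction}

Fix a closed connected symplectic manifold $(M,\om)$ of dimension $2n>0$. Given a compatible almost complex structure $J$, write $\hbar(J)\in(0,\infty]$ for the least area of a nonconstant $J$-holomorphic sphere. Following Kerman \cite{Ke}, we call
$$
\hbar=\sup_J\hbar(J)
$$
the \emph{quantum limit} of $(M,\om)$.

A theorem of Newman \cite{Ne} says that a nontrivial finite group acting effectively on a closed manifold cannot be uniformly close to the identity. We prove the corresponding statement for Hofer's metric, with $\hbar$ as the measure of closeness. The method is the one developed in \cite{Ke}, after Chekanov \cite{Ch}. The curvature of a Floer equation bounds the energy of the relevant solutions. When this bound is less than $\hbar$ no sphere can bubble off, so the identity of the Morse complex factors through periodic orbits, whatever $(M,\om)$ may be. Here this factorization is made equivariant and then iterated.

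\subsection{Definitions}

A {\bf Hamiltonian} is a smooth function $H$ on $S^1\times M$, where $S^1=\R/\mathbb Z$. Its vector field is given by $\om(X_H,\cdot)=-dH_t$, its flow is $\phi_H^t$, and we put $\phi_H=\phi_H^1$. The maps $\phi_H$ form the group $\Ham(M,\om)$. Set
$$
\|H\|=\int_0^1\big(\max H_t-\min H_t\big)\,dt,\qquad
\|\phi\|=\inf\{\|H\| : \phi_H=\phi\}.
$$
{\bf Hofer's metric} is the bi-invariant metric $d_{\mathrm H}(\phi,\psi)=\|\phi^{-1}\psi\|$. By reparameterizing time we can make $H_t$ vanish for $t$ near $0$ without changing $\phi_H$ or $\|H\|$. The Hamiltonians
$$
H^{(2)}(t,x)=2H(2t,x),\qquad \bar H(t,x)=-H(-t,x)
$$
generate $\phi_H^2$ and $\phi_H^{-1}$.

We call $\phi_H$, and also $H$, {\bf nondegenerate} if $1$ is not an eigenvalue of $d\phi_H$ at any point of the fixed point set $\Fix(\phi_H)$. Noncontractible orbits are included throughout. If a power of $\phi$ is nondegenerate, then so is $\phi$.

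\subsection{Results}

\begin{Theorem}\label{newman}
Every nontrivial finite subgroup of $\Ham(M,\om)$ contains an element $\phi$ with $\|\phi\|\geq\hbar/100$.
\end{Theorem}

The bound does not depend on the group, and nothing is assumed about $[\om]$ or $c_1(M)$. When $\hbar=\infty$, the theorem says that there is no such subgroup.

Polterovich \cite{Po} showed that $\Ham(M,\om)$ is torsion free when $M$ is symplectically aspherical. Atallah and Shelukhin \cite{AS} extended this to Calabi--Yau and negative monotone manifolds. In the same paper they proved the first theorem of Newman type: if $(M,\om)$ is \emph{monotone}, then some neighborhood of the identity, in Hofer's metric or in the spectral metric, contains no nontrivial finite subgroup. Shelukhin \cite{Sh3} has treated $p$-adic groups in the aspherical case. For arbitrary closed manifolds, Bai, Shelukhin, Wilkins and Xu \cite{BSWX} recently proved that Hamiltonian torsion forces uniruledness.

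To our knowledge, Newman's theorem for Hofer's metric has remained open for uniruled manifolds which are not monotone. Theorem \ref{newman} settles it in all cases. We do not consider the spectral metric.

\begin{Corollary}\label{kernel}
Let $\rho_0,\rho_1$ be homomorphisms from a finite group $G$ to $\Ham(M,\om)$. If $d_{\mathrm H}(\rho_0(g),\rho_1(g))<\hbar/100$ for every $g\in G$, then $\ker\rho_0=\ker\rho_1$.
\end{Corollary}

To see this, apply Theorem \ref{newman} to $\rho_1(\ker\rho_0)$ and to $\rho_0(\ker\rho_1)$.

Theorem \ref{newman} is deduced from a statement about periodic points.

\begin{Theorem}\label{growth}
Let $h$ be a real number with $0<h<\hbar$, and let $\phi\neq\id$ satisfy $\|\phi\|<h/100$. There is a constant $c>0$ with the following property. Suppose that $d_{\mathrm H}(\phi,\psi)<c$, that $k\geq1$, that $\psi^{2^k}$ is nondegenerate, and that $\|\psi^{2^j}\|<h/100$ for $0\leq j\leq k$. Then
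$$
\#\Fix(\psi^{2^k})\cdot\|\psi^{2^k}\|\geq 2^k c.
$$
\end{Theorem}

Taking $\psi=\phi$ gives a Conley-type theorem valid on every closed symplectic manifold.

\begin{Corollary}\label{conley}
If all the maps $\phi^{2^k}$ are nondegenerate and $\sup_k\|\phi^{2^k}\|<\hbar/100$, then $\#\Fix(\phi^{2^k})\geq c'\,2^k$ for some $c'>0$ and all $k\geq 1$. In particular, $\phi$ is not a pseudo-rotation.
\end{Corollary}

We attach to each short nondegenerate Hamiltonian a number $\Theta(H)$. It is a truncated spectral norm plus twice the total length of a truncated barcode. We show that $\Theta$ at least doubles when $H$ is replaced by $H^{(2)}$, and that it depends only on $\phi_H$.

Several ingredients come from earlier work. The doubling uses Seidel's equivariant pair-of-pants product \cite{Se}. That this product doubles total bar length, by semicontinuity in the equivariant parameter, is due to Shelukhin \cite{Sh1}. The use of the Steenrod square of the point class to reverse the triangle inequality for spectral invariants comes from \cite{Sh2}; see also \cite{CGG}. Our treatment of short Hamiltonian loops is related to that of McDuff \cite{Mc}, and it uses continuation elements as in \cite{KS}. What is added here is to combine the two doubling phenomena in one inequality, and to carry out every step under the quantum limit. No virtual techniques are needed.

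\subsection{Examples}

\subsubsection{Rotations of spheres}
On the two-sphere of area $A$ one has $\hbar=A$, and the rotation through $2\pi j/p$ has norm at most $A|j|/p$. So a single torsion element can be arbitrarily small, and it is necessary to pass to its powers. The case $p=3$ shows that the constant $1/100$ in Theorem \ref{newman} cannot be replaced by a number larger than $1/3$.

For a product of two spheres, of areas $A$ and $B$, with any closed symplectic manifold $N$, one has $\hbar\geq\min\{A,B,\hbar_N\}$. Here $\hbar_N$ is the quantum limit of $N$. These manifolds carry many finite group actions. If $A/B$ is irrational the periods of $\om$ are dense, so no information can be drawn from the action spectrum alone.

\subsubsection{Small infinite groups}
Let $g$ be supported in a ball which is displaced by $\sigma$, and let $\phi=g\sigma g^{-1}\sigma^{-1}$. Then $\phi^k=g^k\sigma g^{-k}\sigma^{-1}$, so $\|\phi^k\|\leq2\|\sigma\|$ for all $k$. Every Hofer ball about the identity therefore contains infinite cyclic groups, and finiteness cannot be dropped from Theorem \ref{newman}.

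\begin{Question}
Does Theorem \ref{newman} hold with the constant $1/3$? Does it hold for compact subgroups of the Hofer completion of $\Ham(M,\om)$?
\end{Question}

\section{Floer theory modulo the quantum limit}

\subsection{Starting data}

Fix a real number $h$ with $0<h<\hbar$, and put
$$
\eps=h/100 .
$$
Choose $J_0$ with $\hbar(J_0)>h$. The Cayley transform $J\mapsto(J+J_0)^{-1}(J-J_0)$ identifies the compatible almost complex structures with a convex set. By Gromov compactness there are $h'>h$ and a convex open neighborhood $\JJ$ of $J_0$ on which $\hbar(J)>h'$; compare \cite[\S2]{Ke}.

Choose a Morse function with exactly one local minimum and one local maximum, which is Morse--Smale for the metric $\om(\cdot,J_0\cdot)$. The letter $f$ always denotes a sufficiently small nonzero multiple of this function. The minimum point of $f$ is $m$ and its maximum point is $m'$. Let $b=\dim H_*(M;\F_2)$.

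For a field $K$ of characteristic two, $\Lambda_K$ is the ring of series $\sum a_iq^{\lambda_i}$ with $a_i\in K$ and $0\leq\lambda_i\to\infty$. It is a valuation ring, with valuation $v$ and maximal ideal $\mm$. The valuation of a vector or matrix is the least valuation of its entries. We write $\Lambda=\Lambda_{\F_2}$.

\subsection{Weights and standing assumptions}\label{weights}

Let $\Sigma$ be a sphere with cylindrical ends. One end is the output, where $s\to+\infty$. The others are inputs, where $s\to-\infty$. We equip $\Sigma$ with a family $J_z$ of compatible almost complex structures and with a $1$-form with values in $C^\infty(M)$. On each end this form equals $H\,dt$ for a nondegenerate Hamiltonian $H$, which depends on the end.

In all our cases the form is locally $H_s\,dt$ for a holomorphic coordinate $s+it$, away from at most one branch point. Floer's equation, the energy and the curvature are
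$$
\p_su+J_z(\p_tu-X_{H_s})=0,\qquad E(u)=\int_\Sigma|\p_su|^2\,ds\,dt,\qquad \kappa=\p_sH_s\,ds\wedge dt .
$$
If $u$ has inputs $x_i$ and output $y$, then Stokes' theorem gives
\begin{equation}\label{stokes}
E(u)=\int_\Sigma u^*\om+\sum_i\int_0^1H(t,x_i(t))\,dt-\int_0^1H(t,y(t))\,dt+\int_\Sigma\kappa(u).
\end{equation}
Choose a number $\lambda\geq\int_\Sigma\max_M\kappa$, called the {\bf offset}. We take equality unless we say otherwise, and we keep the offset constant in a family of equations. The {\bf weight} $w(u)$ is the right side of \eqref{stokes} with its last term replaced by $\lambda$. It depends only on the homotopy class of $u$, it is additive under gluing, and
$$
0\leq E(u)\leq w(u).
$$

We make three assumptions.
\begin{description}
\item[A1] The structures $J_z$ lie in $\JJ$ and are taken as close to $J_0$ as we need. (In \S\ref{loops} we also use their pull-backs by symplectomorphisms.)
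\item[A2] Only solutions with $w(u)<h$ are considered. A rigid one is counted modulo two, with the factor $q^{w(u)}$.
\item[A3] The moduli spaces are regular.
\end{description}

Since $\JJ$ is open, {\bf A3} is achieved by a generic choice of $J_z$ \cite{FHS}, together, where necessary, with a small compactly supported perturbation of the $1$-form. We keep the same formula for $w$ after such a perturbation. By compactness, a small enough perturbation creates no solution of negative weight.

By {\bf A1} and {\bf A2} no sphere can bubble off. When a solution of weight less than $h$ breaks, each piece has weight less than $h$. The usual identities of Floer theory therefore hold modulo $q^h$. The symbols $\equiv$ and $\simeq$ denote congruence and chain homotopy modulo $q^h$, unless another modulus is named. We use the following standard operations.

\smallskip
\noindent{\bf (F1)} For nondegenerate $H$, let $C(H)$ be the free $\Lambda$-module on all $1$-periodic orbits. The Floer differential satisfies $d^2\equiv0$ and $v(d)>0$.

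\smallskip
\noindent{\bf (F2)} Fix a nondecreasing function $\chi(s)$ which goes from $0$ to $1$ on a compact interval. The homotopy $F+\chi(s)(G-F)$ has offset $\int_0^1\max(G_t-F_t)\,dt$. It defines a chain map $\Phi_{FG}\colon C(F)\to C(G)$. Glue it to the reverse homotopy and then scale $G-F$ to zero. Along this family $\int\max\kappa\leq\|G-F\|$, so
$$
\Phi_{GF}\Phi_{FG}\simeq q^{\|G-F\|}\id .
$$
If only $J$ is changed, the continuation map is the identity modulo $\mm$, and so is an isomorphism. It intertwines the other operations up to homotopy. For this reason we omit $J$ from the notation.

\smallskip
\noindent{\bf (F3)} Counting Floer cylinders with $u(0,0)$ equal to a generic point of $M$ gives a chain map $\pp\colon C(H)\to C(H)$. Up to homotopy, it does not depend on the point and it commutes with the maps $\Phi_{FG}$.

\smallskip
\noindent{\bf (F4)} The substitution $(s,t)\mapsto(-s,-t)$ identifies $C(\bar H)$ with the dual of $C(H)$, and $\Phi_{\bar G\bar F}$ with the transpose of $\Phi_{FG}$.

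\smallskip
\noindent{\bf (F5)} Consider solutions for $(f,J_0)$ of energy at most $h$. There are no $J_0$-holomorphic spheres of this area, so $\sup|du|\to0$ as $f\to0$. Such solutions are therefore null-homotopic. On the cylinder they are gradient lines of $f$, and they are regular \cite{Fl,HS,SZ}. Hence $C(f)$ is the Morse complex, with a line from $x$ to $y$ weighted by $q^{f(x)-f(y)}$. The elementary divisors of its differential have exponents at most $\|f\|$, and its homology has rank $b$. The point $m$ spans a direct summand with zero differential. Finally, $\pp(m')=q^{\|f\|}m$, and $\pp$ vanishes on the other critical points.

\subsection{Short complexes}

Let $E(\beta)$ be the complex with basis $e,e'$, where $de=q^\beta e'$ and $de'=0$.

\begin{Lemma}\label{normal}
Let $C$ be a finitely generated free $\Lambda_K$-module, with an endomorphism $d$ such that $d^2\equiv0$ modulo $q^c$.
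\begin{enumerate}
\item Modulo $q^{c/2}$ we have $C\cong V\oplus\bigoplus_iE(\beta_i)$, where $d|_V=0$ and $0\leq\beta_i<c/2$.
\item The summands $E(0)$ split off modulo $q^c$. If a chain map between two such complexes is a quasi-isomorphism modulo $\mm$, then it induces an isomorphism of the remaining parts modulo $q^c$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\beta=v(d)$. If $\beta\geq c/2$ there is nothing to prove in (1). Otherwise write $d=q^\beta d_1$. Modulo $\mm$, the map $d_1$ is nonzero and has square zero. So there is a basis which contains vectors $e$ and $e'=d_1e$. By subtracting multiples of $e$ from the other basis vectors $g$, we arrange that no $dg$ has an $e'$-component.

From $d^2e\equiv0$ we get $de'\equiv0$ modulo $q^{c-\beta}$. The $e'$-component of $d^2g$ is $q^\beta$ times the $e$-component of $dg$, so the latter also vanishes modulo $q^{c-\beta}$. Thus $E(\beta)$ splits off modulo $q^{c-\beta}$. The block of $d$ on the span of the vectors $g$ still has square zero modulo $q^c$, and (1) follows by induction.

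When $\beta=0$ this splitting holds modulo $q^c$. Once all the summands $E(0)$ are removed, the differential vanishes modulo $\mm$. The chain map induced on what remains is then bijective modulo $\mm$, and hence bijective.
\end{proof}

We call $C$ {\bf short} if, modulo $q^{40\eps}$, it has the form
$$
V\oplus\bigoplus_{i=1}^rE(\beta_i),\qquad d|_V=0,\qquad 0\leq\beta_i\leq3\eps .
$$
The $\beta_i$ are the exponents below $40\eps$ of the elementary divisors of $d$, so they are determined by $C$. Put $\ell(C)=\sum\beta_i$. For a map $A$ between short complexes, let $A^V$ be its block from $V$ to $V$. We regard a cycle $\pi$ as a chain map from $\Lambda_K$, so that $\pi^V$ is its $V$-component.

\begin{Lemma}\label{blocks}
Let $A$ and $B$ be chain maps modulo $q^c$ between short complexes, where $c\leq40\eps$. Then $(BA)^V\equiv B^VA^V$ modulo $q^{c-3\eps}$. Maps which are homotopic modulo $q^c$ have the same block modulo $q^c$.
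\end{Lemma}

\begin{proof}
The image $A(V)$ consists of cycles, so its $e_i$-components vanish modulo $q^{c-3\eps}$. The vector $q^{\beta_i}Be_i'\equiv dBe_i$ has no $V$-component, so the $V$-component of $Be_i'$ vanishes modulo $q^{c-3\eps}$. This proves the first claim. The second holds because $d$ kills $V$ and its image has no $V$-component.
\end{proof}

In particular, if $v(A^V)<c-3\eps$, then this number does not depend on the chosen decompositions.

\begin{Lemma}\label{minors}
Let $C$ be short, with $r$ summands $E(\beta_i)$, and let $\pi$ be a cycle modulo $q^{40\eps}$ with $v(\pi^V)\leq3\eps$. Form the matrix $(d\,|\,\pi)$ by adjoining the column $\pi$ to $d$. Then the least valuation of its minors of size $r+1$ is $\ell(C)+v(\pi^V)$.
\end{Lemma}

\begin{proof}
This least valuation is the sum of the first $r+1$ exponents of the elementary divisors. Modulo $q^{37\eps}$, and after a change of basis, our matrix agrees with a model whose nonzero columns are the $q^{\beta_i}e_i'$ and a vector $\pi^V+\sum c_ie_i'$.

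A nonzero minor of size $r+1$ in the model uses all the rows $e_i'$ and one row from $V$. So the formula holds for the model. The torsion in the cokernel of the model is killed by $q^{6\eps}$, so its first $r+1$ exponents are at most $6\eps$. Exponents less than $37\eps$ are determined by the matrix modulo $q^{37\eps}$, and the lemma follows.
\end{proof}

\subsection{An invariant of short Hamiltonians}

In this subsection $H$ is nondegenerate and $\|H\|<3\eps$. We take $f$ so small that $\|H-f\|+\|f\|<3\eps$, and we write $\Phi=\Phi_{fH}$ and $\Psi=\Phi_{Hf}$.

\begin{Proposition}\label{short}
The complex $C(H)$ is short, $V$ has rank $b$, and $\beta_i\leq\|H\|$ for all $i$.
\end{Proposition}

\begin{proof}
Put $\lambda=\|H-f\|+\|f\|$. Let $P$ be the projection of $C(f)$ onto its summand $V$. By (F5), $q^{\|f\|}(\id-P)$ is null-homotopic. So (F2) gives a map $S$ with
$$
q^\lambda\id\equiv q^{\|f\|}\,\Phi P\Psi+dS+Sd
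$$
on $C(H)$. Decompose $C(H)$ modulo $q^{h/2}$ by Lemma \ref{normal}, and apply this identity to the vector $e'$ of a summand $E(\beta)$.

Modulo $q^{h/2}$ we have $q^\beta P\Psi e'\equiv Pd\Psi e=0$, so $P\Psi e'$ is divisible by $q^{h/2-\beta}$. The $e'$-component of $(dS+Sd)e'$ is divisible by $q^\beta$. Hence $\lambda\geq\min\{\beta,h/2-\beta\}$. This means that $\beta\leq\lambda$ or $\beta>47\eps$.

Summands of the second kind have zero differential modulo $q^{40\eps}$, so $C(H)$ is short. Letting $f\to0$ gives $\beta_i\leq\|H\|$. By Lemma \ref{blocks}, both $\Psi^V\Phi^V$ and $\Phi^V\Psi^V$ are congruent to $q^{\|H-f\|}\id$ modulo $q^{37\eps}$. So $V$ has the same rank as the corresponding summand of $C(f)$, which is $b$.
\end{proof}

Let $\pi_H=\Phi(m)$. This cycle represents the class of a point. Define
$$
\delta(H)=v(\pp^V),\qquad \Theta(H)=2\ell(C(H))+\delta(H),
$$
and the one-sided quantity
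$$
\Theta_f(H)=\ell(C(H))+v(\pi_H^V).
$$
The next proposition shows that these valuations lie in the range where Lemma \ref{blocks} makes them well defined. By (F2), they do not depend on the almost complex structures.

\begin{Proposition}\label{properties}
The following hold.
\begin{enumerate}
\item $v(\pi_H^V)\leq\|H-f\|$.
\item $\Theta(H)=\Theta_f(H)+\Theta_{-f}(\bar H)+\|f\|-\|H-f\|$.
\item $\delta(H)\leq\|H\|$ and $\Theta(H)\leq\#\Fix(\phi_H)\cdot\|H\|$.
\item If $G$ is nondegenerate and $\|G\|<3\eps$, then $|\delta(H)-\delta(G)|\leq\|H-G\|$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Modulo $q^{37\eps}$ we have $\Psi^V\pi_H^V\equiv q^{\|H-f\|}m^V$, and $v(m^V)=0$ by (F5). This gives (1).

By (F4), the cycle $\pi_{\bar H}$ defined using $-f$ is the functional on $C(H)$ which takes the $m'$-coefficient of $\Psi$. Using (F5), (F3) and (F2), we obtain
$$
q^{\|f\|}\,\pi_H\otimes\pi_{\bar H}=\Phi\,\pp\,\Psi\simeq q^{\|H-f\|}\pp .
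$$
By (1), the $V$-block of the left side has valuation less than $6\eps$. So Lemma \ref{blocks} yields
\begin{equation}\label{delta}
\|f\|+v(\pi_H^V)+v(\pi_{\bar H}^V)=\|H-f\|+\delta(H).
\end{equation}
Since $\ell(C(\bar H))=\ell(C(H))$, this is (2).

Combining \eqref{delta} with (1) and letting $f\to0$, we get $\delta(H)\leq\|H\|$. Thus $\Theta(H)\leq(2r+1)\|H\|$, while $\#\Fix(\phi_H)=2r+b$. This proves (3).

Finally, $\Phi_{HG}\,\pp\,\Phi_{GH}\simeq q^{\|H-G\|}\pp$ implies $\delta(H)\leq\|H-G\|+\delta(G)$. By symmetry, (4) follows.
\end{proof}

\subsection{Squaring}

Assume now that $\phi_H^2$ is nondegenerate. We recall the constructions of Seidel \cite{Se}. They count solutions of Floer's equation for almost complex structures parameterized by gradient lines in $S^\infty$, and a variable $\theta$ records the dimension of the parameter space. The equivariant differential lives on the cylinder. The equivariant product lives on the double cover of the cylinder branched at one point, equipped with the pull-back of $H\,dt$. Both have zero curvature.

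Since $\JJ$ is convex, all the required families can be chosen in $\JJ$ and uniformly close to $J_0$. We weight and truncate the counts as in \S\ref{weights}. Gromov compactness, in the form valid for uniformly convergent structures \cite{IS}, leaves only finitely many homotopy classes of weight less than $h$, for all the parameter spaces together. Their Fredholm indices are bounded, so the counts are finite sums and are polynomial in $\theta$. We obtain the following.

\smallskip
\noindent{\bf (E1)} There is an operator $d_\eq$ on $C(H^{(2)})[\theta]$ with $d_\eq^2\equiv0$ and $d_\eq|_{\theta=0}=d$. There is also a chain map
$$
\wp_H\colon\big((C(H)\otimes C(H))[\theta],\,D\big)\to\big(C(H^{(2)})[\theta],\,d_\eq\big).
$$
Here $D=d\otimes1+1\otimes d+\theta(1+\tau)$, and $\tau$ exchanges the two factors.

\smallskip
\noindent{\bf (E2)} The double of the homotopy from $f$ to $H$ defines a chain map $\Phi_\eq\colon C(2f)[\theta]\to C(H^{(2)})[\theta]$, which equals $\Phi_{2f,H^{(2)}}$ at $\theta=0$. Moreover,
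$$
\wp_H\circ(\Phi_{fH}\otimes\Phi_{fH})\simeq\Phi_\eq\circ\wp_f ;
$$
compare \cite{Wi}. To get this homotopy, pull back $\big(f+\chi(s-s_0)(H-f)\big)dt$ to the branched cover and let $s_0$ run over $\R$. The offset is $2\int_0^1\max(H_t-f)\,dt$ for every $s_0$, so \S\ref{weights} applies.

\smallskip
\noindent{\bf (E3)} Modulo $\mm$ we have $d_\eq=\theta(1+\iota)$, where $\iota$ shifts an orbit of $H^{(2)}$ by half a period. Also modulo $\mm$, we have $\wp_H(x\otimes y)=0$ for orbits $x\neq y$, and
$$
\wp_H(x\otimes x)=\theta^{\nu(x)}x^{(2)} .
$$
Here $x^{(2)}$ is the doubled orbit and $\nu(x)\geq0$ is an integer. This is the computation in \cite[\S6]{Se}. It is stated there for exact manifolds. However, solutions of weight zero stay in a small neighborhood of one orbit, so the computation is local. It applies here as it does in \cite{Sh1,CGG}.

\begin{Proposition}\label{double}
If $\phi_H^2$ is nondegenerate and $\|H\|<\eps$, then $\Theta(H^{(2)})\geq2\Theta(H)$.
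\end{Proposition}

\begin{proof}
Take $f$ with $\|H-f\|+\|f\|<\eps$. We will show that
\begin{equation}\label{onesided}
\Theta_{2f}(H^{(2)})\geq2\Theta_f(H).
\end{equation}
The same inequality then holds for $\bar H$ and $-f$. The term $\|f\|-\|H-f\|$ doubles when $(H,f)$ is replaced by $(H^{(2)},2f)$. So Proposition \ref{properties}(2) will complete the proof.

Extend scalars to $\Lambda_K$, where $K=\F_2(\theta)$. Let $T$ and $C_\eq$ be the source and target of $\wp_H$.

\smallskip
\emph{Step 1: the complex $T$.} Work modulo $q^{40\eps}$. Write $C(H)$ as a direct sum of the complexes $E(\beta_i)$ and of $b$ summands $\Lambda g_j$ with zero differential. Then $T$ splits into three kinds of summands.

For distinct summands $X$ and $Y$ of $C(H)$, the complex $(X\otimes Y)\oplus(Y\otimes X)$ is acyclic modulo $\mm$. It is therefore a sum of copies of $E(0)$. Each $g_j\otimes g_j$ spans a summand with zero differential. In $E(\beta)\otimes E(\beta)$ we have
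\begin{align*}
D(e\otimes e')&=\theta(e\otimes e'+e'\otimes e)+q^\beta e'\otimes e',\\
D(\theta\,e\otimes e+q^\beta e\otimes e')&=q^{2\beta}e'\otimes e',
\end{align*}
so this summand is $E(0)\oplus E(2\beta)$.

It follows that $T$ is short, that its $V$ has rank $b$, and that $\ell(T)=2\ell(C(H))$. If $\pi_H^V=\sum c_jg_j$, then the cycle $\pi_H\otimes\pi_H$ has $V$-component $\sum c_j^2\,g_j\otimes g_j$. This has valuation $2v(\pi_H^V)$.

\smallskip
\emph{Step 2: the complex $C_\eq$.} Modulo $\mm$, the homology of $T$ has the basis $\{x\otimes x\}$. By (E3), the homology of $C_\eq$ has the basis $\{x^{(2)}\}$, and $\wp_H$ is a quasi-isomorphism modulo $\mm$. Lemma \ref{normal}(2) now shows that $C_\eq$ is short, that its $V$ has rank $b$, that $\wp_H^V$ is invertible, and that
\begin{equation}\label{eqlength}
\ell(C_\eq)=2\ell(C(H)).
\end{equation}

\emph{Step 3: the class of a point.} As in (F5), when $f$ is small and the structures are close to $J_0$, the solutions counted by $\wp_f$, and by $d_\eq$ on $C(2f)[\theta]$, are null-homotopic. Their weights are thus differences of critical values. Since $m$ is the unique minimum, a solution whose inputs are all $m$ has output $m$ and weight zero. So (E3) gives
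$$
d_\eq m\equiv0,\qquad \wp_f(m\otimes m)\equiv\theta^{\nu(m)}m .
$$

Hence $\pi_\eq=\Phi_\eq(m)$ is a cycle, and it specializes to $\pi_{H^{(2)}}$ at $\theta=0$. By (E2), the cycles $\wp_H(\pi_H\otimes\pi_H)$ and $\theta^{\nu(m)}\pi_\eq$ are homologous. Since $\theta$ is a unit of $\Lambda_K$ and $\wp_H^V$ is invertible,
\begin{equation}\label{eqpoint}
v(\pi_\eq^V)=2v(\pi_H^V)<2\eps .
\end{equation}

\emph{Step 4: setting $\theta=0$.} By Step 2 and Proposition \ref{short}, the complexes $C_\eq$ and $C(H^{(2)})$ have the same number of summands $E(\beta)$, namely $r=(\#\Fix(\phi_H^2)-b)/2$.

Each minor of $(d_\eq\,|\,\pi_\eq)$, in the basis of orbits, is a polynomial in $\theta$ with coefficients in $\Lambda$. Its valuation in $\Lambda_K$ is the least valuation of a coefficient. This is at most the valuation of its constant term, which is the corresponding minor of $(d\,|\,\pi_{H^{(2)}})$. Applying Lemma \ref{minors} to both matrices, we get
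$$
\ell(C_\eq)+v(\pi_\eq^V)\leq\Theta_{2f}(H^{(2)}).
$$
By \eqref{eqlength} and \eqref{eqpoint}, this is \eqref{onesided}.
\end{proof}

\subsection{Comparing Hamiltonians with the same time-one map}\label{loops}

To apply Proposition \ref{double} repeatedly, we must replace $H^{(2)}$ by a shorter Hamiltonian generating $\phi_H^2$. For homotopic paths, the solutions of Floer's equation can be identified as in \cite[\S2]{Ke}. Our two paths need not be homotopic, and a direct comparison could pass through almost complex structures with small spheres. We avoid these by multiplying with a cycle of the loop formed by the two paths.

\begin{Proposition}\label{reset}
Let $F$ and $G$ be nondegenerate, with $\phi_F=\phi_G$ and $\|F\|+\|G\|<3\eps$. Assume that $F_t=0$ for $t$ near $0$. Then $\Theta(F)=\Theta(G)$.
\end{Proposition}

\begin{proof}
The loop $\varrho_t=\phi_G^t(\phi_F^t)^{-1}$ is generated by $L=G-F\circ\varrho_t^{-1}$, and $\|L\|<3\eps$. Let $C^\varrho(H)$ be the complex of a Hamiltonian $H$ defined with structures $\varrho_t^*J_t$, where $J_t\in\JJ$. These structures have no spheres of area at most $h'$.

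The substitution $u(s,t)\mapsto\varrho_t(u(s,t))$ preserves energy. It identifies $C^\varrho(H)$ with $C(L+H\circ\varrho_t^{-1})$, and it respects $\pp$. So $C^\varrho(F)=C(G)$. Also, by Proposition \ref{short}, the complex $C^\varrho(f)$ is short for small $f$, and its $V$ has rank $b$.

We need a second, smaller quantum limit. The closed convex hull of the loop $\varrho_t^*J_0$ is compact. So it has a convex open neighborhood $\JJ'$ on which $\hbar(J)>2h_0$, for some $0<h_0<\eps$. All the structures below are taken in $\JJ'$, so that \S\ref{weights} also applies with $(\JJ',h_0)$ in place of $(\JJ,h)$.

Fix the data defining $C(F)$ and $C^\varrho(F)$. Decrease $h_0$ so that both their differentials vanish modulo $q^{h_0}$. Only then choose $f$, with $2\|f\|<h_0$.

\smallskip
\emph{Step 1: a cycle in $C^\varrho(f)$.} Fill the loop $\varrho_t^*J_t$ by a disc in $\JJ'$, and equip the plane with the form $\chi(s)f\,dt$. Counting these Floer caps gives an element $\upsilon\in C^\varrho(f)$. It is a cycle modulo $q^{h_0}$.

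Modulo $q^{h_0}$, the complex $C^\varrho(f)$ is isomorphic to $C(f)$ by (F2). So at least $(\#\Crit f-b)/2$ of its exponents $\beta_i$ are at most $\|f\|$. Since its $V$ has rank $b$, these are all of the $\beta_i$. The $e_i$-components of $\upsilon$ therefore vanish modulo $q^{h_0-\|f\|}$. Deleting them, we obtain an element $a$ which is a cycle modulo $q^{40\eps}$ and which satisfies
$$
a\equiv\upsilon\pmod{q^{h_0-\|f\|}} .
$$

\emph{Step 2: multiplication by $a$.} Start from the cylinder with the form $F\,dt$. Remove a point from the region where $F$ vanishes, and make it a new input with the form $(1-\chi(s))f\,dt$. On the resulting surface $\Sigma$ there is a map $\vartheta\colon\Sigma\to S^1$ which equals $t$ on the new input and on the output, and equals $0$ on the old input.

Take $J_z$ in $\varrho_{\vartheta(z)}^*\JJ$ and close to $\varrho_{\vartheta(z)}^*J_0$. No $J_z$ has a sphere of area at most $h'$. So we obtain a chain map modulo $q^h$,
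$$
\mu\colon C^\varrho(f)\otimes C(F)\to C^\varrho(F).
$$
Moving a marked point from the old input to the output shows that $\pp\mu\simeq\mu(1\otimes\pp)$. Hence, modulo $q^{40\eps}$, the map $A=\mu(a\otimes\cdot\,)$ is a chain map and $\pp A\simeq A\pp$.

\smallskip
\emph{Step 3: the leading term of $A$.} Glue the cap of Step 1 into the new input. The total offset is $\max f-\min f=\|f\|$. Now scale $f$ to zero. Modulo $q^{h_0}$, this gives
$$
\mu(\upsilon\otimes\cdot\,)\simeq q^{\|f\|}\,\Xi ,
$$
where $\Xi\colon C(F)\to C^\varrho(F)$ is a continuation map in which only the almost complex structure changes.

The differentials vanish modulo $q^{h_0}$, so this homotopy is a congruence. Thus $A\equiv q^{\|f\|}\Xi$ modulo $q^{h_0-\|f\|}$. Since $h_0>2\|f\|$, it follows that $A=q^{\|f\|}A'$, where $A'$ is the identity modulo $\mm$.

So $A'$ is an isomorphism of complexes modulo $q^{39\eps}$, and $\ell(C(F))=\ell(C(G))$. By Lemma \ref{blocks}, the block $(A')^V$ is invertible, and it intertwines the two maps $\pp^V$ modulo $q^{36\eps}$. Since $\delta(F)$ and $\delta(G)$ are less than $3\eps$, they are equal.
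\end{proof}

\section{Proof of Theorem \ref{growth}}

Choose $H$ with $\phi_H=\phi$ and $\|H\|<\eps$, vanishing for $t$ near $0$. Let $H_i$ be nondegenerate Hamiltonians which converge to $H$ in $C^\infty$. We first show that
\begin{equation}\label{positive}
\liminf_i\delta(H_i)>0 .
\end{equation}

Pick a point $z$ which is not fixed by $\phi$. Define $\pp$ on $C(H_i)$ using generic points $z_i\to z$, and structures which converge to $J_0$. Since $v(\pp)\leq\delta(H_i)<\eps$, there is a Floer cylinder $u_i$ for $H_i$ with $u_i(0,0)=z_i$ and $E(u_i)\leq\delta(H_i)$. If \eqref{positive} failed, a subsequence of the $u_i$ would converge on compact sets to a Floer cylinder for $H$ of zero energy. This would be a $1$-periodic orbit starting at $z$, which is impossible.

Choose $c>0$ with $2c\leq\liminf_i\delta(H_i)$ and $\|H\|+c<\eps$. Let $\psi$ and $k$ be as in the theorem. Write $\psi=\phi\circ\phi_Q$, where $\|Q\|<c$ and $Q$ vanishes for $t$ near $0$. Then
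$$
G_0=H+Q\circ(\phi_H^t)^{-1}
$$
generates $\psi$. It satisfies $\|G_0-H\|<c$ and $\|G_0\|<\eps$. By Proposition \ref{properties}(4),
$$
\Theta(G_0)\geq\delta(G_0)\geq c .
$$

For $1\leq j\leq k$, choose $G_j$ which generates $\psi^{2^j}$, vanishes for $t$ near $0$, and has $\|G_j\|<\eps$. Since $\psi^{2^k}$ is nondegenerate, so are all the $G_j$. For $j<k$, the Hamiltonians $G_{j+1}$ and $G_j^{(2)}$ have the same time-one map, and the sum of their norms is less than $3\eps$. So Propositions \ref{reset} and \ref{double} give
$$
\Theta(G_{j+1})=\Theta(G_j^{(2)})\geq2\Theta(G_j).
$$
Together with Proposition \ref{properties}(3), this yields
$$
\#\Fix(\psi^{2^k})\cdot\|G_k\|\geq\Theta(G_k)\geq2^kc .
$$
Taking the infimum over $G_k$ completes the proof. \qed

\section{Proof of Theorem \ref{newman}}

Suppose that every element of some nontrivial finite subgroup has norm less than $\hbar/100$. Choose a real number $h<\hbar$ such that all these norms are less than $h/100$. Let $\phi\neq\id$ be an element of the subgroup, let $N$ be its order, and let $c$ be the constant given by Theorem \ref{growth}.

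There is a $\phi$-invariant Morse function $g$ on $M$, by \cite{Wa}. Fix $k\geq1$ so large that
\begin{equation}\label{large}
2^kc>\#\Crit(g)\cdot h/100 .
\end{equation}
For $s>0$ put $\psi=\phi\circ\phi_g^s$. The two factors commute, so
$$
\psi^{2^j}=\phi^{2^j}\circ\phi_g^{2^js}\qquad\text{and}\qquad\big(\psi^{2^k}\big)^N=\phi_g^{2^kNs}.
$$

Take $s$ small. By the first identity, $d_{\mathrm H}(\phi,\psi)<c$ and $\|\psi^{2^j}\|<h/100$ for $0\leq j\leq k$. The map $\phi_g^{2^kNs}$ is nondegenerate, and its fixed points are the critical points of $g$. By the second identity, $\psi^{2^k}$ is therefore nondegenerate and $\Fix(\psi^{2^k})\subset\Crit(g)$. Theorem \ref{growth} now gives
$$
2^kc\leq\#\Fix(\psi^{2^k})\cdot\|\psi^{2^k}\|\leq\#\Crit(g)\cdot h/100 ,
$$
which contradicts \eqref{large}. \qed

\end{document}
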